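\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rank}{rank}
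\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}
\title{Calder\'on's inequalities and the existence of wavelets\\ for arbitrary dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all pairs of an invertible matrix and a lattice in $\R^n$ for which the Calder\'on sum of every wavelet frame lies between the frame bounds. No counting estimate is assumed, and the generator is only required to be in $L^2$. The sole obstruction is a sublattice on which a power of the dilation acts integrally with large index. Whenever it occurs, there is an orthonormal wavelet whose Calder\'on sum has essential infimum zero. As a consequence we characterize the pairs that admit an orthonormal wavelet, and show that they are exactly those that admit a wavelet frame.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

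\section{Introduction}

Let $A\in GL_n(\R)$, $B=A^t$ and $\delta=|\det A|$. Let $\Gamma\subset\R^n$ be a full-rank lattice, rescaled to have covolume one, and let $\Lambda=\Gamma^\perp$ be its dual. The affine system and the Calder\'on sum of $\psi\in L^2(\R^n)$ are
\[
\cA(\psi)=\{\psi_{j,\gamma}=\delta^{-j/2}\psi(A^{-j}\cdot-\gamma)\}_{j\in\Z,\,\gamma\in\Gamma},
\qquad
\cC_\psi(\xi)=\sum_{j\in\Z}|\wh\psi(B^j\xi)|^2 .
\]
When $\cA(\psi)$ is a frame of $L^2(\R^n)$ with bounds $0<a\le b<\infty$, one expects that
\begin{equation}\label{eq:calderon}
a\le \cC_\psi(\xi)\le b\qquad\text{for a.e. }\xi\in\R^n .
\end{equation}
On the line this is due to Chui and Shi \cite{CS}, and the upper bound is always true \cite{HLW}. The main theorem of Barbieri, Hern\'andez and Mayeli \cite{BHM} gives the lower bound, for families of automorphisms of LCA groups, under two hypotheses. One is a local integrability condition on $\psi$. The other, called Property X, amounts in the present setting to
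\begin{equation}\label{eq:X}
N_j:=\#(\Lambda\cap B^j\BB)\le c\,(1+\delta^j)\qquad(j\in\Z),
\end{equation}
where $\BB$ is the open unit ball. Bownik and Lemvig \cite{BL} conjectured that for Parseval frames no hypothesis is needed, and van Velthoven and Voigtlaender \cite{VV} have recently given a counterexample.

\medskip

In this paper we find the exact hypothesis. Suppose that $B^qL\subset L$ for an integer $q\ne0$ and a subgroup $L\subset\Lambda$, possibly zero, and let $d=[L:B^qL]$. We call $(q,L)$ a \emph{divergent pair} of index $d$ if
\begin{equation}\label{eq:divergent}
d>\delta^{q}\qquad\text{and}\qquad\sum_{k=1}^\infty\frac{d^k}{N_{qk}}=\infty .
\end{equation}
Our main result, Theorem \ref{theo:main}, states that \emph{\eqref{eq:calderon} holds for every frame $\cA(\psi)$ if and only if there is no divergent pair of index $d\ge2$}. We deduce in Theorem \ref{theo:existence} that \emph{an orthonormal wavelet exists if and only if there is a divergent pair of some index $d\geq1$}, and that the same condition is equivalent to the existence of a frame $\cA(\psi)$. This solves the existence problem for orthonormal wavelets raised in \cite{Wang,Speegle}; see also \cite{BR20,BS}. For instance, the matrix $\diag(\lambda,1/\lambda)$ with $\lambda>1$ has a wavelet with integer translations exactly when some positive power of $\lambda$ is an integer. Our results concern the powers of one matrix acting on $\R^n$. We do not treat the more general groups and families of automorphisms allowed in \cite{BHM}.

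\medskip

The proof of the lower bound starts, as in \cite{Laugesen,HLW,FL}, by testing the frame condition on all translates of one function. This gives a series of nonnegative trigonometric polynomials on a compact group whose sum is at least $a$ on a dense set, and one has to show that its integral is at least $a$. Without \eqref{eq:X} we have no uniform control of the tails. Instead we construct an invariant mean which vanishes on closed nowhere dense sets and creates no new frequencies in series whose terms have spectra of bounded rank (Proposition \ref{prop:mean}). With this mean, mass can escape only along frequencies that recur at infinitely many scales. The Skolem--Mahler--Lech theorem and Krull's intersection theorem show that such frequencies come from a subgroup $L$ as above.

\medskip

The closest earlier results are the following.

In \cite{BL} the Calder\'on formula for Parseval frames is proved under the counting estimate \eqref{eq:X}. In \cite{FL} the lower bound is proved for generalized shift-invariant frames that have an unconditional convergence property, and an independence condition on the lattices is shown to imply that property. The idea that the arithmetic of the lattices can replace a counting estimate appears there.

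In \cite{EV} the inequalities \eqref{eq:calderon} are obtained for all $(A,\Gamma)$, but only for those $\psi$ that generate a Bessel sequence along every relatively separated subset of $\R^n\rtimes\langle A\rangle$. We put no condition on $\psi$.

In \cite{VV} orthonormal wavelets with $\cC_\psi\le1/3$ are constructed for $\Gamma=\Z^2$ and $A=\diag(\lambda,1/2)$, $\lambda\ge2$, by adapting an example of Bownik and Rzeszotnik \cite{BR04} based on nested lattices. Our Proposition \ref{prop:construction} uses nested lattices for the same purpose, and covers every pair for which a counterexample exists.

In \cite{BS} the pairs admitting a wavelet \emph{set} are characterized, extending the planar result of \cite{IW}. That criterion is the case $L=\{0\}$ of \eqref{eq:divergent}. We use it in Theorem \ref{theo:existence}, and the replacement scheme in Proposition \ref{prop:construction} is modelled on its proof, with subspaces in place of sets.

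\paragraph{Keywords:} Calder\'on sum; wavelet frames; nonexpansive dilations; invariant means.

\section{Preliminaries}

We use $\wh f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$ and write $\Lambda_j=B^{-j}\Lambda$. For a discrete subgroup $\Delta\subset\R^n$ let $N(\Delta)=\#(\Delta\cap\BB)$, so that $N_j=N(\Lambda_j)$. If $\Delta$ has full rank, $\R^n/\Delta$ carries the Lebesgue measure of a fundamental domain.

\subsection{Counting estimates and resonance}

\begin{lemma}\label{lem:counting}
For every compact $K\subset\R^n$ there is a constant $c_K$ such that, for all discrete subgroups $\Delta'\subset\Delta$ and all $\xi\in\R^n$:
\begin{itemize}
\item[i.] $\#(K\cap(\xi+\Delta))\le c_KN(\Delta)$;
\item[ii.] at most $c_KN(\Delta)/N(\Delta')$ of the cosets of $\Delta'$ contained in $\xi+\Delta$ meet $K$;
\item[iii.] if $\Delta$ has full rank, the image of $K$ in $\R^n/\Delta$ has measure at most $|K+\BB|/N(\Delta)$.
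\end{itemize}
Moreover, if $L$ is a discrete subgroup, $C\in GL_n(\R)$, $CL\subset L$ and $d=[L:CL]$, then
\begin{equation}\label{eq:growth}
N(C^{-k}L)\asymp d^k\qquad(k\ge0).
\end{equation}
\end{lemma}
\begin{proof}
An open ball of radius $1/2$ contains at most $N(\Delta)$ points of $\xi+\Delta$, which gives i. A coset of $\Delta'$ that meets $K$ has at least $N(\Delta')$ points in $K+\BB$. Together with i.\ for the closure of $K+\BB$, this gives ii. Taking $\Delta'=\Delta$ and integrating over $\R^n/\Delta$, it gives iii. Finally, $C^{-k}L$ consists of $d^k$ cosets of $L$, each of which meets a fixed fundamental parallelepiped of $L$ in its real span. So both bounds in \eqref{eq:growth} follow from i.
\end{proof}

\begin{definition}
The pair $(A,\Gamma)$ is \emph{resonant} if there are $q\in\Z\setminus\{0\}$ and a subgroup $L\subset\Lambda$ with $B^qL\subset L$ such that $d=[L:B^qL]$ is at least $2$ and satisfies \eqref{eq:divergent}.
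\end{definition}

\begin{remark}
Property X excludes resonance. Indeed $N_{qk}\gtrsim d^k$ by \eqref{eq:growth}, so \eqref{eq:X} forces $d\le\max(1,\delta^q)$. The converse fails, see Example \ref{ex:triangular}.
\end{remark}

\subsection{The frame condition}

The next computation is standard, see \cite{HLW,Laugesen}.

\begin{lemma}\label{lem:frame}
Let $\cA(\psi)$ be a frame with bounds $a,b$, let $K\subset\R^n$ be compact, and let $p_j=\int_K|\wh\psi(B^j\xi)|^2d\xi$. There are trigonometric polynomials $P_j\ge0$ on $\R^n$, with frequencies in $\Lambda_j\cap(K-K)$, such that
\[
a|K|\le\sum_{j\in\Z}P_j(x)\le b|K|\qquad\text{for all }x\in\R^n .
\]
The constant coefficient of $P_j$ is $p_j$, all its coefficients have modulus at most $p_j$, and
\begin{equation}\label{eq:pj}
p_j\le b\,|K+\BB|/N_j .
\end{equation}
\end{lemma}
\begin{proof}
Let $\wh f=\one_K$ and $P_j(x)=\sum_\gamma|\langle f(\cdot-x),\psi_{j,\gamma}\rangle|^2$. The bounds on $\sum P_j$ are the frame inequalities. Put $u_j=\one_K\overline{\wh\psi(B^j\cdot)}$. The functions $\delta^{j/2}e^{2\pi i\gamma\cdot B^j\xi}$ form an orthonormal basis of $L^2(\R^n/\Lambda_j)$, so
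\[
P_j(x)=\int_{\R^n/\Lambda_j}\Big|\sum_{\lambda\in\Lambda_j}u_j(\xi+\lambda)e^{-2\pi ix\cdot\lambda}\Big|^2d\xi
=\sum_{\alpha\in\Lambda_j}e^{2\pi i\alpha\cdot x}\int_{\R^n}u_j(\xi)\overline{u_j(\xi+\alpha)}\,d\xi .
\]
As $\|u_j\|_2^2=p_j$, this proves the claims on the coefficients. The translates $\psi_{0,\gamma}$ have Bessel bound $b$, that is, $\sum_{\lambda\in\Lambda}|\wh\psi(\cdot+\lambda)|^2\le b$ a.e. So $p_j$ is at most $b$ times the measure of the image of $K$ in $\R^n/\Lambda_j$, and \eqref{eq:pj} follows from Lemma \ref{lem:counting}.
\end{proof}

\section{Invariant means}\label{sec:means}

In this section $M$ is a finite or countable direct sum of copies of $\Z[1/\nu]$, for a fixed integer $\nu\ge1$, with the discrete topology. Its dual $X$ is a compact metrizable group with Haar probability measure, and $e_\alpha$ is the character of $X$ given by $\alpha\in M$. For $f\in L^\infty(X)$, the set $\spec f\subset M$ is the support of its Fourier transform.

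A subgroup $V\subset M$ is \emph{pure} if $M/V$ is torsion free. If $U,V$ are pure, $U$ has finite rank and $U\not\subset V$, then $\rank(U\cap V)<\rank U$. We write $E_V$ for averaging over the annihilator $V^\perp\subset X$. This positive operator keeps the Fourier coefficients in $V$ and deletes the others.

\subsection{Resamplings}

A \emph{resampling} is a positive linear map $\rho:L^\infty(X)\to L^\infty(X)$ with $\rho1=1$ that commutes with translations and with multiplication by continuous functions. Then $m(f)=\int\rho f$ is a translation-invariant mean. Conversely, an invariant mean $m$ on $L^\infty(X)$ is the Haar integral on $C(X)$, so $|m(\chi f)|\le\|\chi\|_1\|f\|_\infty$ for $\chi\in C(X)$, and the formula
\[
\int\chi\,\rho f=m(\chi f)\qquad(\chi\in C(X))
\]
defines a resampling. Studying a mean through the numbers $m(\overline{e_\alpha}f)$ is familiar from the theory of thin sets, see \cite{LP}.

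The resamplings form a convex set which is closed under composition and compact for pointwise weak$^*$ convergence. Limits of sequences of resamplings are taken in this topology, along a fixed free ultrafilter. Every resampling satisfies $|\rho f|\le\rho|f|$ and has the following two properties.
\begin{itemize}
\item[(R1)] It fixes continuous functions. Hence $\rho\one_F\le\one_F$ for every closed $F\subset X$.
\item[(R2)] If $\spec f$ lies in a coset $\alpha+M'$ of a subgroup $M'\subset M$, then so does $\spec\rho f$. Indeed, the condition says that $\overline{e_\alpha}f$ is invariant under $M'^\perp$.
\end{itemize}

We call $\rho$ \emph{generic} if $\rho\one_F=0$ for every closed nowhere dense $F$. The generic resamplings form a closed convex set, and by (R1) a product with one generic factor is generic. They exist by a classical argument (cf.\ \cite{Rudin}): the functions that vanish a.e.\ on some dense open set form a proper translation-invariant ideal of $L^\infty(X)$, and the Markov--Kakutani theorem provides an invariant mean among the states that annihilate it.

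\subsection{Series of bounded rank}

Fix an integer $r\ge0$. A \emph{label} is a pair $(V,\Sigma)$, where $V$ is a pure subgroup of rank at most $r$ and $\Sigma\subset M$ is a coset of $V$ or is empty. The set $\cL_r$ of labels is a countable compact subset of $2^M\times2^M$. The labels with $0\notin\Sigma$ form a closed subset $\cL_r^0$.

The \emph{level} of a label is $\rank V$ if $\Sigma=\emptyset$, and $\rank V+1$ otherwise. Let $\cK_s$ be the set of labels of level at most $s$, so that $\cK_{-1}=\emptyset$ and $\cK_{r+1}=\cL_r$. If $(V_i,\Sigma_i)\to(V,\Sigma)$, then by purity $V\subset V_i$ and $\Sigma\subset\Sigma_i$ for large $i$, and then the levels are equal only if the labels are. Therefore
\begin{equation}\label{eq:level}
\text{every accumulation point of $\cK_s$ lies in $\cK_{s-1}$.}
\end{equation}

A \emph{term} with label $(V,\Sigma)$ is a pair $(Q,h)$ of functions in $L^\infty(X)$ such that
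\[
|h|\le Q,\qquad\spec Q\subset V,\qquad\spec h\subset\Sigma .
\]
For closed $\cK\subset\cL_r$, let $\cS(\cK)$ be the convex cone of all countable sums $z=\sum_i(Q_i,h_i)$ of terms with labels in $\cK$ for which $\|z\|:=\|\sum_iQ_i\|_\infty<\infty$. These sums converge a.e.\ and in $L^1$, and terms with the same label can be merged. Resamplings act on pairs componentwise. By (R2) they send a term to a term with the same label.

For finite $\Phi\subset M$, the \emph{trace} of a label on $\Phi$ is $(V\cap\Phi,\Sigma\cap\Phi)$. A \emph{$\Phi$-term} is defined like a term, except that the spectral conditions are weakened to $\Phi\cap\spec Q\subset V$ and $\Phi\cap\spec h\subset\Sigma$. Let $\cS_\Phi(\cK)$ be the set of finite sums of $\Phi$-terms with labels in $\cK$. The following compactness lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:closed}
For closed $\cK\subset\cL_r$, each $\cS_\Phi(\cK)$ is closed under bounded weak$^*$ limits, and $\cS(\cK)=\bigcap_\Phi\cS_\Phi(\cK)$.
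\end{lemma}

\begin{definition}
A resampling $\rho$ is \emph{$r$-tame} if $\int\rho h=0$ for all $(Q,h)\in\cS(\cL_r^0)$.
\end{definition}

A resampling need not commute with infinite sums. The next lemma describes the error.

\begin{lemma}\label{lem:defect}
Let $z=\sum_iz_i\in\cS(\cL_r)$, where $z_i$ is a term with label $\lambda_i$. Let $\rho$ be a resampling and let $y=\rho z-\sum_i\rho z_i$.
\begin{itemize}
\item[i.] We have $y\in\cS(\cL_r)$.
\item[ii.] If $\rho$ is $r$-tame, then $y\in\cS(\cK)$, where $\cK$ is the set of subsequential limits of $(\lambda_i)$.
\end{itemize}
\end{lemma}
\begin{proof}
The pair $y$ is the bounded weak$^*$ limit of $y_k=\rho\sum_{i>k}z_i$. By Lemma \ref{lem:closed} it suffices to fix a finite set $\Phi$ and show that, for large $k$, $y_k$ lies in $\cS_\Phi(\cL_r)$, respectively in $\cS_\Phi(\cK)$.

i. Let $\Phi'=\Phi\cup(\Phi-\Phi)$. Projecting onto finitely many summands of $M$ and reducing modulo a large prime $p$, we get a homomorphism $\pi:M\to\mathbb F_p^l$ that sends every linearly independent subset of $\Phi'$ to an independent family. For every label, $\dim\pi(V)\le r$, because finitely generated subgroups of $V$ are free of rank at most $r$. Sort the terms with $i>k$ into finitely many groups according to $(\pi V,\pi\Sigma)$. The two components of the sum over one group have spectra in $\pi^{-1}\pi V$ and $\pi^{-1}\pi\Sigma$, and by (R2) this remains true after applying $\rho$. The pure subgroup $V'$ generated by $\Phi'\cap\pi^{-1}\pi V$ has rank at most $r$, and $\Phi\cap\pi^{-1}\pi\Sigma$ lies in one coset of $V'$. So each group contributes one $\Phi$-term to $y_k$.

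ii. For large $i$, the label $\lambda_i=(V_i,\Sigma_i)$ has the same trace on $\Phi$ as some label in $\cK$. Sort the terms $z_i=(Q_i,h_i)$ with $i>k$ by their traces, and let $I$ be one group. If $\alpha\in\Phi\setminus\Sigma_i$ for $i\in I$, then $\sum_I(Q_i,\overline{e_\alpha}h_i)\in\cS(\cL_r^0)$, so $\alpha\notin\spec\rho\sum_Ih_i$. If $\alpha\in\Phi\setminus V_i$ for $i\in I$, the terms $(Q_i,\overline{e_\alpha}Q_i)$ show in the same way that $\alpha\notin\spec\rho\sum_IQ_i$. So $\rho\sum_Iz_i$ is a $\Phi$-term with label in $\cK$.
\end{proof}

In particular every resampling preserves $\cS(\cL_r)$, and an $r$-tame one preserves $\cS(\cL_r^0)$. Hence the closed convex set of $r$-tame resamplings is closed under composition.

\subsection{A generic tame mean}

\begin{proposition}\label{prop:mean}
For every $r\ge0$ there is a resampling that is both generic and $r$-tame.
\end{proposition}
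\begin{proof}
For $r=0$ each $Q_i$ is constant and each $h_i$ is a multiple of a character. The series converge uniformly, so every resampling is $0$-tame. Now let $r\ge1$, and let $m$ be the mean of a generic $(r-1)$-tame resampling. We write $\cS=\cS(\cL_r)$, and ``tame'' means $r$-tame.

\medskip\noindent
\emph{Step 1. There are a generic $\sigma$ and a tame $\tau$ that agree on every single term.}

Let $U$ be pure of rank at most $r$. We claim that the resampling with mean $m\circ E_U$ is tame. Consider a term $(Q,h)$ with label $(V,\Sigma)\in\cL^0_r$. If $U\subset V$, then $E_Uh=0$. Otherwise $(E_UQ,E_Uh)$ is a term with label $(U\cap V,U\cap\Sigma)\in\cL^0_{r-1}$. The claim thus follows from the choice of $m$.

List the pure subgroups of rank at most $r$ as $V_1,V_2,\dots$, with repetitions allowed, and fix $k\geq1$. For $S\subset\{1,\dots,k\}$ let $\rho_S$ be the resampling with mean $m\circ\prod_{i\in S}E_{V_i}$. Then $\rho_\emptyset$ is generic, and by the claim $\rho_S$ is tame for $S\neq\emptyset$. If $i\le k$ and $\spec f\subset V_i$, then $\rho_Sf=\rho_{S\triangle\{i\}}f$. Indeed, both sides have spectrum in $V_i$, and their coefficients at $\alpha\in V_i$ agree because $E_{V_i}$ fixes $\overline{e_\alpha}f$. For $T\subset\{1,\dots,k\}$ define
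\[
\omega_T=\prod_{\#S\text{ odd}}\rho_{S\triangle T},
\]
with the sets $S$ taken in an order that does not depend on $T$. If $\#T$ is odd, one factor is $\rho_\emptyset$, so $\omega_T$ is generic. If $\#T$ is even, all factors are tame, so $\omega_T$ is tame. Also $\omega_Tf=\omega_{T\triangle\{i\}}f$ when $\spec f\subset V_i$. Hence the average of the $\omega_T$ over odd sets and their average over even sets agree on functions with spectrum in some $V_i$, $i\le k$, and therefore on functions with spectrum in a coset of such a $V_i$. Let $\sigma$ and $\tau$ be the limits of these two averages as $k\to\infty$.

\medskip\noindent
\emph{Step 2. There are a generic $\sigma_1$ and a tame $\tau_1$ with $(\sigma_1-\tau_1)\cS\subset\cS$.}

Write $y\in\cS(\cK_s)$ as a sum of terms $y_i$ with distinct labels, and put $y'=\sum\tau y_i=\sum\sigma y_i$ and $y''=\tau y-y'$. By Lemma \ref{lem:defect} and \eqref{eq:level},
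\[
y'\in\cS(\cK_s),\qquad y''\in\cS(\cK_{s-1}),\qquad(\sigma-\tau)y+y''=\sigma y-y'\in\cS ,
\]
where $y''=0$ if $s=0$. Given $z\in\cS$, define $z_{u,s}\in\cS(\cK_s)$ for $u\ge0$ and $0\le s\le r+1$ by
\[
z_{0,r+1}=z,\qquad z_{0,s}=0\quad(s\le r),\qquad z_{u+1,s}=z_{u,s}'+z_{u,s+1}'' ,
\]
with $z''_{u,r+2}=0$. Then $\sum_sz_{u,s}=\tau^uz$. The pairs $Y_u=\sum_ss\,z_{u,s}$ satisfy $\|Y_u\|\le(r+1)\|z\|$ and $\tau Y_u-Y_{u+1}=\sum_sz_{u,s}''$. Consequently
\[
(\sigma-\tau)\tau^uz+\tau Y_u-Y_{u+1}\in\cS .
\]
Apply $\tau^{t-1-u}$ and average over $0\le u<t$. The terms containing $Y$ telescope, and we obtain
\[
(\sigma^{(t)}-\tau^t)z+\frac{\tau^tY_0-Y_t}{t}\in\cS,
\qquad\text{where}\quad
\sigma^{(t)}=\frac1t\sum_{u=0}^{t-1}\tau^{t-1-u}\sigma\tau^u .
\]
Each $\sigma^{(t)}$ is generic and each $\tau^t$ is tame. By Lemma \ref{lem:closed} we can take $\sigma_1=\lim\sigma^{(t)}$ and $\tau_1=\lim\tau^t$.

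\medskip\noindent
\emph{Step 3. Conclusion.}

Let $\eta=\sigma_1-\tau_1$, and form $\sigma_1^{(t)}$ from $\sigma_1,\tau_1$ as in Step 2. Expand $\sigma_1^t=(\tau_1+\eta)^t$ into words in $\tau_1$ and $\eta$. Every word preserves $\cS$, and the words with exactly one $\eta$ add up to $t(\sigma_1^{(t)}-\tau_1^t)$. First components of elements of $\cS$ are nonnegative, so for $z\in\cS$ the pair $t(\sigma_1^{(t)}-\tau_1^t)z\in\cS$ has norm at most $\|\sigma_1^tz\|\le\|z\|$. Thus both components of $(\sigma_1^{(t)}-\tau_1^t)z$ are bounded by $\|z\|/t$. The generic resampling $\lim\sigma_1^{(t)}$ therefore agrees on $\cS$ with the tame resampling $\lim\tau_1^t$, and so it is tame.
\end{proof}

\section{Boundedness of the Calder\'on sum}

\subsection{Lower bounds on a dense set}

Let $M$ and $X$ be as in Section \ref{sec:means}.

\begin{proposition}\label{prop:dense}
For $j\in\Z$ let $P_j\ge0$ be continuous on $X$, with spectrum in a pure subgroup $V_j$ of rank at most $n$, and suppose that $W=\sum_jP_j\le b$. Suppose that $\Z$ is partitioned into finitely many sets $J$, each with a pure subgroup $U_J$ of finite rank such that:
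\begin{itemize}
\item[i.] if $\alpha$ lies in $V_j$ for infinitely many $j\in J$, and for every $k$ it lies in the group generated by the sets $\spec P_j$ with $j\in J$, $|j|>k$, then $\alpha\in U_J$;
\item[ii.] $\sum_{j\in J}\|E_{U_J}P_j\|_\infty<\infty$.
\end{itemize}
If $W\ge a$ on a dense subset of $X$, then $\int W\ge a$.
\end{proposition}
\begin{proof}
We show that, if $V$ is a pure subgroup of finite rank or $V=M$, there is an invariant mean $m_V$ such that
\begin{equation}\label{eq:mV}
m_V=m_V\circ E_V,\qquad m_V(W)=\int W,\qquad m_V(\one_F)=0
\end{equation}
for every closed nowhere dense set $F$ invariant under $V^\perp$. This suffices. Indeed, $W$ is lower semicontinuous, so $\{W\le a-\epsilon\}$ is closed and nowhere dense, and $\int W=m_M(W)\ge a-\epsilon$ for all $\epsilon>0$.

We argue by induction on the rank, treating $V=M$ last. So we may assume that $m_{V\cap U_J}$ exists whenever $V\not\subset U_J$. Let $\sigma$ be the product of the corresponding resamplings, or the identity if there are none. By positivity and (R1), each factor sends $E_VW=\sum_jE_VP_j$ to a function that is at least $E_VW$, and by \eqref{eq:mV} that function has the same integral. Hence $\sigma E_VW=E_VW$.

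Let $\rho$ be generic and $n$-tame. With $R^J_k=\sum_{j\in J,\,|j|>k}E_VP_j$ we have
\[
\rho E_VW=E_VW+\sum_J\Theta_J,\qquad\Theta_J=\lim_{k\to\infty}\rho R_k^J\geq 0,
\]
the limits being decreasing. We claim that $\sigma\Theta_J=0$. If $V\subset U_J$, then $R_k^J\to0$ uniformly by ii., so $\Theta_J=0$. Assume now that $V\not\subset U_J$.

Let $\alpha\in\spec\Theta_J$. By (R2), $\alpha$ lies in $V$ and in all the groups generated by spectra that appear in i. It also lies in $V_j$ for infinitely many $j\in J$. Otherwise $(R_k^J,\overline{e_\alpha}R_k^J)\in\cS(\cL^0_n)$ for large $k$, and tameness would give $\alpha\notin\spec\rho R^J_k$. Thus $\spec\Theta_J\subset V\cap U_J$.

Fix $\epsilon>0$ and let $O$ be the union over $k$ of the interiors of the sets $\{R_k^J\le\epsilon\}$. It is dense. Indeed, given a nonempty open set $O'$, some partial sum of $\sum_{j\in J}E_VP_j$ exceeds $\sup_{O'}\sum_{j\in J}E_VP_j-\epsilon$ at a point of $O'$, hence on an open subset of $O'$, and there the remainder is at most $\epsilon$. By (R1), $\Theta_J\le\epsilon$ a.e.\ on $O$. As $\Theta_J$ is invariant under $(V\cap U_J)^\perp$, the same bound holds a.e.\ on $O+(V\cap U_J)^\perp$, which is a union of countably many translates of $O$. So $\Theta_J\le\epsilon+b\one_F$, where $F$ is closed, nowhere dense and invariant under $(V\cap U_J)^\perp$. One factor of $\sigma$ annihilates $\one_F$, so $\sigma\one_F=0$ by (R1). Hence $\sigma\Theta_J\le\epsilon$, which proves the claim.

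We conclude that $\sigma\rho E_VW=E_VW$. Since $\sigma\rho$ is generic, $m_V(f)=\int\sigma\rho E_Vf$ satisfies \eqref{eq:mV}.
\end{proof}

\subsection{Recurrent frequencies}

We use two classical theorems. By the Skolem--Mahler--Lech theorem \cite{Lech}, a linear recurrence sequence of rational numbers with infinitely many zeros vanishes on an infinite arithmetic progression. By Krull's theorem \cite[Theorem 10.17]{AM}, if $M_0$ is a finitely generated $\Z[t]$-module, every element of $\bigcap_kt^kM_0$ is annihilated by a polynomial in $1+t\Z[t]$. We write $\Q\Lambda$ for the rational span of $\Lambda$.

\begin{lemma}\label{lem:arithmetic}
The set $\Z$ can be partitioned into finitely many progressions $\{s+qk:k\ge0\}$, $q\neq0$, each with a $\Q$-subspace $H\subset\Q\Lambda$ and a subgroup $L\subset\Lambda$ such that, for $C=B^q$:
\begin{itemize}
\item[i.] $CH=H$, $CL\subset L$, and $\kappa(\Lambda\cap H)\subset L$ for some integer $\kappa\ge1$;
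\item[ii.] if $C^k\beta\in\Q\Lambda$ for infinitely many $k\ge0$, and $\beta\in\sum_{l\ge k}C^{-l}\Lambda$ for all $k\ge0$, then $\beta\in H$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $U$ be the set of $v\in\Q\Lambda$ for which there is $q_0\ge1$ with $B^{q_0k}v\in\Q\Lambda$ for all $k\in\Z$. It is a finite-dimensional $\Q$-space, so one $q_0$ serves for all $v\in U$, and $B^{q_0}U=U$. Partition $\Z$ into $2q_0$ progressions with $q=\pm q_0$, and fix one of them.

Let $H$ be the space of $v\in U$ annihilated by a monic integer polynomial in $C$. Then $CH=H$. The group $\sum_{k\ge0}C^k(\Lambda\cap H)\subset\Q\Lambda$ is finitely generated, so multiplying it by a suitable $\kappa$ gives a subgroup $L\subset\Lambda$. This proves i.

Let $\beta$ be as in ii. Any $n+1$ vectors of $\Q\Lambda$ are dependent over $\Q$, so $Y=\Q[C]\beta$ has finite dimension. Let $\varphi_1,\dots,\varphi_m:Y\to\Q$ be linear forms whose common kernel is $Y\cap\Q\Lambda$. The linear recurrence sequence $k\mapsto\sum_i\varphi_i(C^k\beta)^2$ has infinitely many zeros. Hence there are $k_0$ and $l\ge1$ with $C^{k_0+lk}\beta\in\Q\Lambda$ for all $k\ge0$. The injective map $C^l$ sends the $\Q$-span of these vectors into itself, hence onto itself, so the same holds for $k<0$. Thus $C^{k_0}\beta\in U$, and so $\beta\in U$.

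Finally, apply Krull's theorem to $M_0=\sum_{l\ge0}C^{-l}\Lambda$, with $t$ acting as $C^{-1}$. It shows that $\beta$ is annihilated by an element of $1+C^{-1}\Z[C^{-1}]$, hence by a monic integer polynomial in $C$.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{theo:main}
For $A\in GL_n(\R)$ and a lattice $\Gamma$ of covolume one, the following are equivalent.
\begin{itemize}
\item[i.] The pair $(A,\Gamma)$ is not resonant.
\item[ii.] Whenever $\psi\in L^2(\R^n)$ and $\cA(\psi)$ is a frame with bounds $a,b$, we have $a\le\cC_\psi\le b$ almost everywhere.
\item[iii.] Whenever $\cA(\psi)$ is an orthonormal basis, we have $\essinf\cC_\psi>0$.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly ii.\ implies iii., and Proposition \ref{prop:construction} below shows that iii.\ implies i. Assume i., and let $\cA(\psi)$ be a frame with bounds $a,b$.

Let $K\subset\R^n$ be compact. If $\delta\ne1$, choose an eigenvalue $\mu$ of $B$ with $|\mu|\ne1$ and a nonzero $\R$-linear $\ell:\R^n\to\mathbb C$ with $\ell\circ B=\mu\ell$, and require that $K\cap\ker\ell=\emptyset$. The sets $B^jK$ then have bounded overlap. So, in the notation of Lemma \ref{lem:frame},
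\begin{equation}\label{eq:overlap}
\sum_{j\in\Z}\delta^jp_j=\sum_{j\in\Z}\int_{B^jK}|\wh\psi|^2<\infty\qquad\text{if }\delta\ne1 .
\end{equation}
It suffices to prove that $a|K|\le\int_K\cC_\psi\le b|K|$ for all such $K$.

The rational span of $\bigcup_j\Lambda_j$ is a finitely generated module over the principal ideal domain $\Q[t,t^{-1}]$, with $t$ acting as $B$. It is therefore a finite direct sum of cyclic modules. A cyclic summand with generator $v$ has a $\Q$-basis of vectors $B^iv$, where $i$ runs over $\Z$ or over a finite interval. For a suitable $\nu$, the $\Z[1/\nu]$-span $M$ of all these basis vectors contains $\Lambda$ and is invariant under $B^{\pm1}$. So $M$ is a group as in Section \ref{sec:means}, and it contains every $\Lambda_j$.

Since $M\subset\R^n$, the natural homomorphism from $\R^n$ to the dual $X$ of $M$ has dense range. The $P_j$ extend to nonnegative trigonometric polynomials on $X$, with spectra in the pure subgroups $V_j=M\cap\Q\Lambda_j$ of rank $n$. Their sum $W$ is at least $a|K|$ on a dense set. It is at most $b|K|$ everywhere, by continuity of the partial sums. In particular
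\[
\int_K\cC_\psi=\sum_jp_j=\int_XW\le b|K| .
\]
It remains to check the hypotheses of Proposition \ref{prop:dense}. For each progression $J=\{s+qk:k\geq0\}$ of Lemma \ref{lem:arithmetic}, put $U_J=M\cap B^{-s}H$. Hypothesis i.\ follows from part ii.\ of that lemma, applied to $\beta=B^s\alpha$. For $j=s+qk$ we have
\[
\Lambda_j\cap U_J=B^{-s}C^{-k}(\Lambda\cap H)\subset\kappa^{-1}B^{-s}C^{-k}L .
\]
Let $d=[L:CL]$. By Lemma \ref{lem:counting} this group has $O(d^k)$ points in $K-K$, so
\[
\|E_{U_J}P_{s+qk}\|_\infty\lesssim d^k\,p_{s+qk} .
\]
If $d=1$, the right side is summable because $\sum p_j<\infty$. If $2\le d\le\delta^q$, it is summable by \eqref{eq:overlap}. In the remaining case $d\geq2$ and $d>\delta^q$, so $\sum_kd^k/N_{qk}<\infty$, since the pair is not resonant. By Lemma \ref{lem:counting} we have $N_{qk}=\#(\Lambda_{s+qk}\cap B^{-s}\BB)\lesssim N_{s+qk}$, and summability follows from \eqref{eq:pj}. This proves hypothesis ii., and hence $\int_XW\ge a|K|$.
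\end{proof}

\section{Resonance and the existence of wavelets}

\subsection{Wavelets for resonant pairs}

\begin{proposition}\label{prop:construction}
If $(A,\Gamma)$ is resonant, there is an orthonormal basis $\cA(\psi)$ of $L^2(\R^n)$ with $\essinf\cC_\psi=0$.
\end{proposition}
\begin{proof}
Let $(q,L)$ be a divergent pair of index $d\ge2$. Put $\T=\R^n/\Lambda$ and
\[
C=B^q,\quad L_k=C^{-k}L,\quad\Delta_k=C^{-k}\Lambda,\quad w_k=\frac{d^k}{N_{qk}},\quad\theta=\frac{\delta^q}{d}<1 .
\]
Then $L_k\subset L_{k+1}$ and $L_k\subset\Delta_k$. We have $\sum w_k=\infty$, and $(w_k)$ is bounded by \eqref{eq:growth}.

On the span of $L$ the determinant of $C$ is $\pm d$, so $B$ has an eigenvalue $\mu$ with $|\mu|\ne1$. Take a nonzero $\R$-linear $\ell:\R^n\to\mathbb C$ with $\ell\circ B=\mu\ell$, and let
\[
\Omega=\{\xi: R\le|\ell(\xi)|<R\max(|\mu|,|\mu|^{-1})\} .
\]
The sets $B^j\Omega$ tile $\R^n$ up to a null set. We fix $R$ so large that $\Omega$ contains a fundamental domain $S$ of $\Lambda$. If $\ell$ were injective, $B$ would be a similarity for the norm $|\ell|$, and $d=|\mu|^{q\rank L}$ could not exceed both $1$ and $\delta^q=|\mu|^{qn}$. So $\ker\ell\ne\{0\}$, and $|\Omega|=\infty$.

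\medskip\noindent
\emph{Step 1. Pieces.} A \emph{piece of order $k$} consists of a measurable set $Z\subset\T$ and a function $h\in L^2(\Omega)\subset L^2(\R^n)$ such that
\[
\sum_{\lambda\in\Delta_k}|h(\xi+\lambda)|^2=\one_Z(C^k\xi),
\]
and such that, on each coset of $\Delta_k$, $h$ is supported in a single coset of $L_k$. For $Z'\subset Z$ let $\cV(Z')=\{u(C^k\cdot)h:u\in L^2(Z')\}$. The orthogonal projection $\Pi$ onto this closed subspace of $L^2(\Omega)$ is
\begin{equation}\label{eq:projection}
\Pi f(\xi)=\one_{Z'}(C^k\xi)\,h(\xi)\sum_{\lambda\in L_k}f(\xi+\lambda)\overline{h(\xi+\lambda)} .
\end{equation}
Here the usual sum over $\Delta_k$ reduces to $L_k$ by the support condition. So $\Pi$ commutes with multiplication by $L_l$-periodic functions for every $l\ge k$.

Fix a countable dense set $\cF\subset L^2(\Omega)$ of bounded functions $f$, each vanishing outside a compact set $K_f$. Below, $c_f$ denotes positive constants that depend on $f$ but not on the pieces. The Cauchy--Schwarz inequality on one coset of $L_k$ and Lemma \ref{lem:counting} give
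\begin{equation}\label{eq:loss}
\|\Pi f\|^2\le c_f\,d^k\,\delta^{-qk}|Z'|=c_f\,\theta^{-k}|Z'|\qquad(f\in\cF).
\end{equation}

\medskip\noindent
\emph{Step 2. A schedule.} Let $\vartheta=\max(\theta,1/d)<1$. There are integers $0=k_0<k_1<\cdots$ and functions $f_1,f_2,\ldots\in\cF$ such that, with $v_i=|K_{f_i}+\BB|$ and $\epsilon_i=v_iw_{k_i}\vartheta^{k_i-k_{i-1}}$,
\begin{equation}\label{eq:schedule}
\sum_{i\ge1}\epsilon_i<\infty,\qquad\sum_{i:\,f_i=f}w_{k_i}=\infty\quad\text{for every }f\in\cF .
\end{equation}
We choose them in finite blocks. The $t$-th block uses a single $f$, and each $f$ is used by infinitely many blocks. For the $t$-th block, pick $l\geq1$ with $|K_f+\BB|(1+\sup_k w_k)\vartheta^l\le2^{-t}$. The series $\sum w_k$ diverges on some residue class modulo $l$. Take consecutive elements of this class, starting at least $l$ beyond the previous block, until their weights $w_k$ first add up to at least $1$. This block contributes at most $2^{-t}$ to $\sum\epsilon_i$.

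\medskip\noindent
\emph{Step 3. The recursion.} We construct pieces $(Z_i,h_i)$ of order $k_i$, with associated spaces $\cV_i(\cdot)$, starting from $Z_0=\T$ and $h_0=\one_S$. For $m<i\le\infty$ put
\[
Z_{m,i}=Z_m\setminus\bigcup_{m<l<i}Z_l .
\]
For finite $i$ these sets partition $\T$. Suppose that the pieces with $m<i$ have been constructed and that the spaces $\cV_m(Z_{m,i})$, $m<i$, are mutually orthogonal. Let $\Pi_i$ be the projection onto their sum. Write $k=k_i$, $f=f_i$ and $g=f-\Pi_if$.

By \eqref{eq:projection}, $g$ vanishes on the cosets of $L_k$ that miss $K_f$. By Lemma \ref{lem:counting}, each coset of $\Delta_k$ contains at most $c_f/w_k$ cosets of $L_k$ that meet $K_f$. In each coset of $\Delta_k$ on which $g\neq0$, select a coset of $L_k$ on which the $\ell^2$ norm of $g$ is largest. The selection is measurable if we fix a fundamental domain of $\Delta_k$ and take the first maximizer in an enumeration of $\Delta_k/L_k$. Let $h_i$ be $g$ divided by that norm on the selected cosets, and zero elsewhere. This defines a piece $(Z_i,h_i)$ of order $k$, and part iii.\ of Lemma \ref{lem:counting} gives
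\begin{equation}\label{eq:Zi}
|Z_i|\le\delta^{qk}v_i/N_{qk}=v_iw_{k_i}\theta^{k_i}\le\theta^{k_{i-1}}\epsilon_i .
\end{equation}
Every element of $\cV_i(Z_i)$ is $g$ times an $L_k$-periodic function, so by \eqref{eq:projection} it is annihilated by $\Pi_i$. Hence orthogonality holds at stage $i+1$. Moreover, the projection of $f$ onto $\cV_i(Z_i)$ equals that of $g$, which is the restriction of $g$ to the selected cosets. Its squared norm is at least $w_k\|g\|^2/c_f$.

\medskip\noindent
\emph{Step 4. Completeness.} In passing from $\Pi_i$ to $\Pi_{i+1}$ we add $\cV_i(Z_i)$ and remove the spaces $\cV_m(Z_{m,i}\cap Z_i)$, $m<i$. By \eqref{eq:loss} and \eqref{eq:Zi}, every $f\in\cF$ satisfies
\[
\|\Pi_{i+1}f\|^2\ge\|\Pi_if\|^2-c_f\epsilon_i+\one_{\{f_i=f\}}\,\frac{w_{k_i}}{c_f}\,\|f-\Pi_if\|^2 .
\]
Summing over $i$ and using \eqref{eq:schedule}, we get $\liminf_i\|f-\Pi_if\|=0$. The spaces $\cV_m^\infty=\cV_m(Z_{m,\infty})$ are mutually orthogonal. Again by \eqref{eq:loss} and \eqref{eq:Zi}, the projection $\Pi_\infty$ onto their sum satisfies
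\[
\|\Pi_\infty f\|^2\ge\|\Pi_if\|^2-c_f\sum_{l\ge i}\epsilon_l .
\]
So $\Pi_\infty f=f$ for all $f\in\cF$, that is, $L^2(\Omega)=\bigoplus_m\cV^\infty_m$.

\medskip\noindent
\emph{Step 5. The wavelet.} Since $\sum|Z_i|<\infty$, the Borel--Cantelli lemma shows that the sets $Z_{m,\infty}$ partition $\T$ up to a null set. Define
\[
\wh\psi(\xi)=\sum_{m\ge0}\one_{Z_{m,\infty}}(\xi)\,h_m(C^{-k_m}\xi).
\]
Then $\sum_{\lambda\in\Lambda}|\wh\psi(\cdot+\lambda)|^2=1$ a.e., so the functions $\psi_{0,\gamma}$ are orthonormal. With $Df=\delta^{1/2}f(B\cdot)$, their Fourier transforms span
\[
\{u\wh\psi:u\in L^2(\T)\}=\bigoplus_mD^{-qk_m}\cV^\infty_m .
\]
The spaces $D^j\cV_m^\infty$, $j\in\Z$, $m\ge0$, form an orthogonal decomposition of $L^2(\R^n)$, and $\wh{\psi_{j,\gamma}}=D^j\wh{\psi_{0,\gamma}}$. Hence $\cA(\psi)$ is an orthonormal basis. Finally, $\cC_\psi\le\sum_m|h_m|^2$ on $\Omega$, so by \eqref{eq:Zi}
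\[
\int_\Omega\cC_\psi\le\sum_{m\geq0}\delta^{-qk_m}|Z_m|\le1+\sum_{m\ge1}v_mw_{k_m}d^{-k_m}\le1+\sum_{m\ge1}\epsilon_m<\infty .
\]
As $|\Omega|=\infty$, we conclude that $\essinf\cC_\psi=0$.
\end{proof}

\subsection{The existence problem}

Bownik and Speegle \cite{BS} proved that, when $\delta>1$, there is a measurable set tiling $\R^n$ both by the powers of $B$ and by $\Lambda$-translations if and only if $\sum_{k\ge1}1/N_{-k}=\infty$. The indicator function of such a wavelet set is the Fourier transform of an orthonormal wavelet.

\begin{theorem}\label{theo:existence}
For $A\in GL_n(\R)$ and a lattice $\Gamma$ of covolume one, the following are equivalent.
\begin{itemize}
\item[i.] Some system $\cA(\psi)$ is an orthonormal basis of $L^2(\R^n)$.
\item[ii.] Some system $\cA(\psi)$ is a frame of $L^2(\R^n)$.
\item[iii.] There is a divergent pair $(q,L)$.
\end{itemize}
\end{theorem}
\begin{proof}
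None of the statements changes if $A$ is replaced by $A^{-1}$, so assume $\delta\ge1$. Clearly i.\ implies ii. Suppose iii.\ holds. If $d\ge2$, then i.\ follows from Proposition \ref{prop:construction}. If $d=1$, then $\delta>1$, $q<0$ and $\sum_k1/N_{-k}=\infty$, so i.\ follows from \cite{BS}.

Suppose ii.\ holds. To prove iii.\ we may assume that the pair is not resonant, so that $a\le\cC_\psi\le b$ by Theorem \ref{theo:main}. As is well known, this rules out $\delta=1$. Indeed, in that case a change of variables in each summand gives
\[
\int|\wh\psi(\xi/t)|^2\,\cC_\psi(\xi)\,d\xi=\int|\wh\psi(\xi)|^2\,\cC_\psi(\xi/t)\,d\xi ,
\]
whence $at^n\le b$ for all $t>0$, which is absurd. So $\delta>1$. Let $K$ be the closed ball of radius $R\ge1$ centered at $0$. By \eqref{eq:pj},
\[
a\le\sum_{j\in\Z}\frac{p_j}{|K|}\le\sum_{j\in\Z}\min\Big(\frac{2^nb}{N_j},\,\frac{\delta^{-j}\|\psi\|_2^2}{|K|}\Big).
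\]
If $\sum_{k\ge1}1/N_{-k}$ were finite, the right side would tend to $0$ as $R\to\infty$, by dominated convergence. Hence $(-1,\{0\})$ is a divergent pair.
\end{proof}

\subsection{Examples}

\begin{corollary}\label{cor:spectral}
Suppose that no eigenvalue of $A$ or $A^{-1}$ is an algebraic integer of modulus greater than one. Then \eqref{eq:calderon} holds for every $\Gamma$ and every frame $\cA(\psi)$. If in addition $|\det A|=1$, there is no frame $\cA(\psi)$ for any lattice.
\end{corollary}
\begin{proof}
If $B^qL\subset L$ with index $d\ge2$, then $B^q$ acts on $L$ by an integer matrix of determinant $\pm d$. One of its eigenvalues is an algebraic integer of modulus greater than one, and so are the $|q|$-th roots of that eigenvalue. Thus the pair is not resonant. If $\delta=1$, there is no divergent pair of index $1$ either.
\end{proof}

In particular, a matrix whose eigenvalues all have modulus one, such as a shear, never admits a wavelet frame. In the plane the series in \eqref{eq:divergent} plays no role in resonance.

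\begin{corollary}\label{cor:plane}
For $n=2$, the pair $(A,\Gamma)$ is resonant if and only if some $B^q$, $q\in\Z$, has an eigenvector in $\Lambda$ with an integer eigenvalue $m$, $|m|\ge2$, while its other eigenvalue $m'$ satisfies $|m'|<1$.
\end{corollary}
\begin{proof}
If $L$ has rank $0$ then $d=1$, and if it has rank $2$ then $d=\delta^q$. So resonance requires $L=\Z v$, $B^qv=mv$ and $d=|m|\geq2$, and then $d>\delta^q$ means $|m'|<1$. Conversely, in this situation a nonzero linear form $\ell$ vanishing at $v$ satisfies $\ell\circ B^q=m'\ell$, and $\ell(\Lambda)$ is discrete. So $\Lambda\cap B^{qk}\BB\subset\R v$ for large $k$. Hence $N_{qk}\lesssim d^k$, and the series diverges.
\end{proof}

\begin{example}
Let $\Gamma=\Z^2$ and $A=\diag(\lambda,1/\mu)$ with $\lambda,\mu>1$. The numbers $N_j$ grow exponentially in $|j|$, so there is no divergent pair of index $1$. By Theorem \ref{theo:existence} and Corollary \ref{cor:plane}, an orthonormal wavelet exists if some positive power of $\lambda$ or of $\mu$ is an integer, and otherwise there is not even a frame. The examples of \cite{VV} are the case $\lambda\ge\mu=2$.
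\end{example}

\begin{example}\label{ex:triangular}
Let $\Gamma=\Z^2$ and consider
\[
B_1=\begin{pmatrix}\pi&1\\0&2/3\end{pmatrix},\qquad B_2=\begin{pmatrix}4&\sqrt2\\0&1/2\end{pmatrix}.
\]
In both cases $\delta>1$ and the contracting eigenline has irrational slope, so wavelet sets exist by \cite{IW}. In both cases the lattice points on the first axis violate \eqref{eq:X}. For $B_1$, every frame satisfies \eqref{eq:calderon}, by Corollary \ref{cor:spectral}. The matrix $B_2$ is resonant, so the Calder\'on formula can fail for an orthonormal wavelet even when the pair admits a wavelet set.
\end{example}

\appendix

\section{Proof of Lemma \ref{lem:closed}}\label{app}

There are finitely many traces on $\Phi$, and $\Phi$-terms with the same trace can be merged. So every $z\in\cS_\Phi(\cK)$ is a sum with one summand for each trace that occurs in $\cK$, and each summand is bounded by $\|z\|$. The conditions defining a $\Phi$-term are weak$^*$ closed, so the first assertion follows from the Banach--Alaoglu theorem. Merging terms by their traces also shows that $\cS(\cK)\subset\cS_\Phi(\cK)$.

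Conversely, let $z=(Q,h)$ belong to every $\cS_\Phi(\cK)$. Take finite sets $\Phi_k$ increasing to $M$ and, for each $k$, a decomposition of $z$ into $\Phi_k$-terms. For a relatively clopen $I\subset\cK$, add the summands of the $k$-th decomposition whose labels lie in $I$. Let $z(I)=(Q(I),h(I))$ be the weak$^*$ limit of these sums along a fixed free ultrafilter. Then $I\mapsto z(I)$ is finitely additive, $|h(I)|\le Q(I)$, and $z(\cK)=z$.

As $I$ decreases to a point $\lambda=(V,\Sigma)$, the functions $Q(I)$ decrease, so $z(I)$ converges in $L^1$ to a pair $(Q_\lambda,h_\lambda)$ with $|h_\lambda|\le Q_\lambda$. If $\alpha\notin V$, then $\alpha$ lies outside the subgroup of every label near $\lambda$, so $\alpha\notin\spec Q(I)$ for small $I$. Hence $\spec Q_\lambda\subset V$, and likewise $\spec h_\lambda\subset\Sigma$. Thus $(Q_\lambda,h_\lambda)$ is a term with label $\lambda$.

By compactness, $I\mapsto\int Q(I)$ extends to a finite Borel measure on $\cK$, which is purely atomic because $\cK$ is countable. So $\sum_\lambda\int Q_\lambda=\int Q$. For finite $F\subset\cK$, shrinking disjoint clopen neighborhoods of the points of $F$ gives
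\[
\Big|h-\sum_{\lambda\in F}h_\lambda\Big|\le Q-\sum_{\lambda\in F}Q_\lambda .
\]
Letting $F$ increase to $\cK$, we obtain $z=\sum_\lambda(Q_\lambda,h_\lambda)\in\cS(\cK)$. \qed

\end{document}
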